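\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Claim}[Theorem]{Claim}

\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathbb A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fB}{\mathfrak B}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title{Abelian degenerations and the irreducibility of isomonodromy equations}
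\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for a type in $\mathrm{DCF}_0$ to be minimal and geometrically trivial. It applies when the equation degenerates, along an invariant hypersurface, to linear flows on abelian varieties, and the first order linearization does not split. It adapts the method by which Jaoui, Jimenez and Pillay lift orthogonality to the constants from a hypersurface.

We verify the criterion for isomonodromic deformations of logarithmic $SL_r$-connections, for every rank, all exponents and every non-isotrivial family of pointed curves, apart from the two cases of order two. This proves the irreducibility, in the sense of Painlev\'e, of the general solution of the Garnier systems and of the Schlesinger systems. It also shows that the nonabelian Gauss--Manin connection of any non-isotrivial family of curves of genus at least two has Zariski dense leaves.
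\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Three lines of work meet in this paper.

The first is Painlev\'e's problem of \emph{irreducibility}: to show that the general solution of a given equation cannot be reached through linear equations, abelian functions and equations of lower order. This was done for the first Painlev\'e equation by Nishioka \cite{Nis} and Umemura \cite{Ume}, and for the sixth by Watanabe \cite{Wat}; see also \cite{CL}. Nagloo and Pillay \cite{NP1,NP2} expressed these results through minimality in $\mathrm{DCF}_0$ and proved geometric triviality for generic parameters. Their study of algebraic relations is continued in \cite{FN,EN}. All this concerns equations of order two. The sixth Painlev\'e equation is the smallest of the Schlesinger systems
\begin{equation}\label{schlesinger}
\frac{\partial A_j}{\partial t_i}=\frac{[A_i,A_j]}{t_i-t_j}\quad(i\neq j),\qquad A_1+\dots+A_n=0,
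\end{equation}
where the $A_j$ are $r\times r$ matrices, taken up to simultaneous conjugation. For $r=2$ these are the Garnier systems, up to an algebraic change of variables \cite{IKSY}. To our knowledge the irreducibility problem for these families has remained open. Results on generic vector fields, such as \cite{Jao}, do not apply to them.

The second is the question of how large the leaves of the nonabelian Gauss--Manin connection are. This connection is the analogue of \eqref{schlesinger} for a family of compact curves. Katzarkov, Pantev and Simpson \cite{KPS} proved density theorems for families with very large monodromy, such as Lefschetz pencils of high degree.

The third is a method of Jaoui, Jimenez and Pillay \cite[Section 6]{JJP}. They attach a valuation to an invariant hypersurface $Z$ of a $D$-variety, and use it to turn a first integral into a splitting of the first order linearization along $Z$. If $Z$ is orthogonal to the constants and no such splitting exists, the ambient equation is orthogonal to the constants. We use this method at the other extreme, where the flow on $Z$ is completely integrable, and we apply the valuation to whole differential subfields rather than to single first integrals.

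Our main result is the following. The terms are defined in Sections 2 and 5.

\begin{Theorem}\label{main}
Let $(K,\delta)$ be an algebraically closed differential field of characteristic zero. Let $(C,p_1,\dots,p_n)$ be a smooth projective pointed curve of genus $g$ over $K$, with $2g-2+n>0$ and with nonzero Kodaira--Spencer class. Let $r\geq2$, and assume that
\[
d=(r^2-1)(g-1)+\tfrac12\,nr(r-1)\geq 2.
\]
Then, for every choice of exponents, the generic type of the isomonodromy equation on the principal component $M$ of the moduli space of logarithmic $SL_r$-connections is minimal, orthogonal to the constants and geometrically trivial.
\end{Theorem}

The variety $M$ has dimension $2d$. It is the only component when $g=0$ or $n=0$, which are the two cases discussed above. Call a solution $a$ \emph{generic} if $\td K(a)/K=2d$. By the theorem, a generic solution has transcendence degree $0$ or $2d$ over every differential extension of $K$. Moreover, if $a_1,\dots,a_s$ are generic solutions, no two of which are interalgebraic over $K$, then
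\[
\td K(a_1,\dots,a_s)/K=2ds.
\]
The condition $d\geq 2$ removes only $(g,n,r)=(0,4,2)$ and $(1,1,2)$. It is needed, since Picard's case of the sixth Painlev\'e equation is not geometrically trivial. The theorem is about generic solutions. Special solutions of lower order, such as hypergeometric ones, exist for some exponents, and we do not classify them.

In Section 3 we prove the general criterion, Theorem \ref{criterion}. In Section 4 we prove a Torelli property and the simplicity of the generic Prym variety of the Hitchin system \cite{Hit}, over an arbitrary fixed pointed curve. In Section 5 we compute the linearization of the isomonodromy equation along the Hitchin system. We then deduce Theorem \ref{main}, irreducibility (Corollaries \ref{irreducible} and \ref{schles}) and the density of leaves (Corollary \ref{dense}).

Two geometric ingredients are known, although we prove the forms we need. The degeneration of isomonodromy to an integrable system is due to Garnier \cite{Gar} in genus zero; for higher genus see \cite{BF,Che}. The passage from connections with a small parameter to connections on a spectral line bundle is the formal WKB construction, given in geometric form by Arinkin \cite{Ari}. The resulting obstruction is an infinitesimal relative of the absence of nonconstant regular functions on moduli spaces of connections \cite{BR}.

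\section{Preliminaries}

All fields have characteristic zero, and we follow \cite{Pil} for stability theory. Let $K$ be an algebraically closed differential field, $p$ a type over $K$, and $L=K\langle a\rangle$ for a realization $a$ of $p$. The \emph{order} of $p$ is $\td L/K$, and will always be finite. A nonalgebraic type is \emph{minimal} if its forking extensions are algebraic. A minimal type is \emph{geometrically trivial} if, over any extension of $K$, pairwise independent realizations of its nonforking extension are independent. The type $p$ is nonorthogonal to a minimal type $q$ exactly when, after enlarging $K$ and taking nonforking extensions, $q$ is realized in $L^{\alg}$.

\begin{Fact}\label{modeltheory}
\begin{itemize}
\item[(i)] A nonalgebraic type of finite order is nonorthogonal to some minimal type \cite[Chapter 2, Section 5]{Pil}.
\item[(ii)] (Hrushovski--Sokolovi\'c, see \cite[Section 2]{NP1}.) A minimal type which is not geometrically trivial is nonorthogonal to the generic type of a strongly minimal commutative definable group, namely the additive group of the constants or a Manin kernel.
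\end{itemize}
\end{Fact}

We will also use Chow's rigidity theorem, for which see \cite[Section 3]{Con}.

\begin{Fact}\label{chow}
Let $k_0\subseteq k$ be algebraically closed fields, and let $A,A'$ be abelian varieties over $k_0$. Every closed subgroup of $A_k$ and every homomorphism $A_k\to A'_k$ is defined over $k_0$.
\end{Fact}

So being defined over $k_0$ is invariant under isogeny, and a $k_0$-model of an abelian variety $J$ is unique when it exists. Given $X\in\Lie J$, we say that \emph{$(J,X)$ is defined over $k_0$} if $J$ has such a model and $X$ is $k_0$-rational.

\begin{Lemma}\label{flows}
Let $J=J_1\times\dots\times J_N$ be a product of pairwise nonisogenous simple abelian varieties over an algebraically closed field $k$. Let $X=(X_1,\dots,X_N)$ be a translation invariant vector field with all $X_i\neq0$, viewed as a derivation of $\ell=k(J)^{\alg}$.
\begin{itemize}
\item[(1)] If $u\in k(J)$ and $Xu$ is regular on an open subset of $J$, then so is $u$.
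\item[(2)] If $u\in\ell$ and $Xu\in k$, then $u\in k$.
\item[(3)] Every algebraically closed $X$-stable field $E$ with $k\subseteq E\subseteq\ell$ is $k(J_I)^{\alg}$ for some $I\subseteq\{1,\dots,N\}$, where $J_I=\prod_{i\in I}J_i$.
\end{itemize}
\end{Lemma}

\begin{proof}
The abelian subvarieties of $J$ are the subproducts. A translation invariant vector field tangent to a subvariety lies in the Lie algebra of its stabilizer. Hence $X$ is tangent to no prime divisor, and a pole of $u$ of order $m$ is a pole of $Xu$ of order $m+1$. This gives (1).

For (2), the normalized trace $u_0\in k(J)$ of $u$ satisfies $Xu_0=Xu$. It is constant by (1), so $Xu=0$. Then $X$ kills the coefficients of the minimal polynomial of $u$ over $k(J)$, and these lie in $k$ by (1).

For (3), the Lie derivative along $X$ acts on $\Omega^1_{\ell/k}=\ell\otimes_kH^0(J,\Omega^1_J)$ as $X\otimes1$ and preserves the subspace $\ell\cdot dE$. It therefore kills the reduced echelon basis of this subspace. By (2), $\ell\cdot dE=\ell\otimes W$ for some $W\subseteq H^0(J,\Omega^1_J)$.

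Choose a dominant generically finite map $Y\to J$ and a dominant map $Y\to Y_0$ with $k(Y_0)^{\alg}=E$. A component of a general fibre of $Y\to Y_0$ gives a subvariety of $J$ whose general tangent space is $W^\perp$. Its stabilizer has Lie algebra $W^\perp$, so $W=H^0(J_I,\Omega^1_{J_I})$ for some $I$. Both $E$ and $k(J_I)^{\alg}$ are then equal to $\{f\in\ell: df\in\ell\otimes W\}$.
\end{proof}

\section{Lifting minimality from a hypersurface}

We keep $K$, $p$ and $L$ as above. We adjoin a transcendental $\hbar$ with $\delta\hbar=0$, and put $D=\hbar\delta$.

\subsection{Abelian degenerations and their linearization}

\begin{Definition}
An \emph{abelian degeneration} of $p$ is an irreducible variety $\cM$ over $K$ with function field $L(\hbar)$, such that:
\begin{itemize}
\item[(1)] $\hbar:\cM\to\A^1$ is a smooth morphism and $D$ preserves $\cO_\cM$;
\item[(2)] the hypersurface $Z=\{\hbar=0\}$ has a smooth proper morphism $\chi$ onto a smooth irreducible variety $B$, whose geometric generic fibre is an abelian variety;
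\item[(3)] the vector field $X$ induced by $D$ on $Z$ is tangent to the fibres of $\chi$.
\end{itemize}
\end{Definition}

Here $Z$ is invariant because $D\hbar=0$, and $X$ is $K$-linear because $D(K)\subseteq\hbar K$. We write $k=K(B)^{\alg}$, $b\in B(k)$ for the generic point, and $J$ for the fibre over $b$, with some choice of origin. The restriction of $X$ to $J$ is regular, hence translation invariant.

Consider the part of the normal bundle of $J$ in $\cM_k$ on which $d\hbar=1$. This is the affine bundle $P\to J$ with fibres
\[
P_z=\{v\in T_z\cM_k: d\hbar(v)=1\}/T_zJ .
\]
It is a torsor under the vector space $T_bB$, so its class is a linear map
\[
e:T_b^*B\longrightarrow H^1(J,\cO_J).
\]

\begin{Definition}
The degeneration is \emph{nonsplit} if $e$ is injective.
\end{Definition}

We can compute $e$ in coordinates. Shrink $B$ so that it has \'etale coordinates $h_1,\dots,h_m$, and remove the corresponding closed subset of $Z$ from $\cM$. Cover $\cM$ by affine open sets $U_\alpha$, and lift $h_i\circ\chi$ to $h_{i,\alpha}\in\cO(U_\alpha)$. The equations $dh_{i,\alpha}=0$, for $1\le i\le m$, define a local section of $P$. Thus, up to sign, $e(dh_i)$ is the class of the cocycle
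\begin{equation}\label{cocycle}
\big((h_{i,\alpha}-h_{i,\beta})/\hbar\big)\big|_J .
\end{equation}

Let $\cO$ be the local ring of $\cM$ at the generic point of $Z$. We denote residues by a bar. Fix lifts $\tilde h_i\in\cO$ of the $h_i$. Since $Xh_i=0$, we have $\delta\tilde h_i=D\tilde h_i/\hbar\in\cO$. Let $g_i\in K(Z)\subseteq k(J)$ be its residue. The next lemma excludes an identity of the kind that characterizes uniform relative internality in \cite[Section 5.2]{JJP}.

\begin{Lemma}\label{nosplitting}
Assume that the degeneration is nonsplit and that $(J,X)$ is as in Lemma \ref{flows}. If
\[
c_1g_1+\dots+c_mg_m=c+Xu\qquad\text{with } c,c_1,\dots,c_m\in k\text{ and } u\in k(J)^{\alg},
\]
then $c_1=\dots=c_m=0$.
\end{Lemma}

\begin{proof}
Taking a normalized trace, we may assume that $u\in k(J)$. Write $\tilde h_i=h_{i,\alpha}+\hbar s_{i,\alpha}$ with $s_{i,\alpha}\in\cO$, and put $u_\alpha=u-\sum_ic_i\bar s_{i,\alpha}$. Then
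\[
Xu_\alpha=\sum_ic_i\,(Dh_{i,\alpha}/\hbar)|_J-c
\]
is regular on $U_\alpha\cap J$. By Lemma \ref{flows}(1), so is $u_\alpha$. But $u_\alpha-u_\beta$ is the combination of the cocycles \eqref{cocycle} with coefficients $c_i$. Hence $e(\sum c_i\,dh_i)=0$.
\end{proof}

\subsection{Residues of differential subfields}

Let $w$ be any extension to $L(\hbar)^{\alg}$ of the valuation of $\cO$. Its residue field is $\ell=K(Z)^{\alg}=k(J)^{\alg}$. Let $\cO^{sh}$ be the strict henselization of $\cO$ determined by $w$. As the residue characteristic is zero, the valuation ring of $w$ is $\bigcup_\nu\cO^{sh}[\hbar^{1/\nu}]$. The ring $\cO^{sh}$ is a union of localizations of \'etale $\cO$-algebras, so it is stable under $D$. Therefore $D$ preserves the valuation ring and the maximal ideal of $w$, and it induces $X$ on $\ell$.

\begin{Proposition}\label{subfields}
Assume that the degeneration is nonsplit and that $(J,X)$ is as in Lemma \ref{flows}. Let $F$ be a differential field with $K\subsetneq F\subseteq L^{\alg}$. Let $E\subseteq\ell$ be the residue field of $F(\hbar)^{\alg}$, and put $k_0=E\cap k$. Then there is a nonempty $I$ such that:
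\begin{itemize}
\item[(1)] $(Ek)^{\alg}=k(J_I)^{\alg}$;
\item[(2)] $\td F/K=\dim J_I+\td k_0/K$;
\item[(3)] $(J_i,X_i)$ is defined over $k_0$ for every $i\in I$.
\end{itemize}
\end{Proposition}

\begin{proof}
The field $E$ is algebraically closed and $X$-stable. In each step of the tower $K(\hbar)\subseteq F(\hbar)^{\alg}\subseteq L(\hbar)^{\alg}$, the transcendence degree of the residue extension is at most that of the extension. The totals agree, since $\dim Z=\td L/K$. So, as in Ziglin's lemma \cite{Zig},
\begin{equation}\label{abhyankar}
\td E/K=\td F/K>0 .
\end{equation}

\begin{Claim}
$E$ is not contained in $k$.
\end{Claim}

\begin{proof}[Proof of the claim]
Suppose that $E\subseteq k$. By \eqref{abhyankar} some $f\in F(\hbar)^{\alg}$ has a residue $h\in k\setminus K$. Write $f=\sum_{j=0}^{\nu-1}\hbar^{j/\nu}f_j$ with $f_j\in\cO^{sh}$.

Suppose that $X\bar f_j\neq0$ for some $j$, and take the least such $j$. Then $X\bar f_j$ is the residue of $\hbar^{-j/\nu}Df\in F(\hbar)^{\alg}$, so it lies in $k$. This contradicts Lemma \ref{flows}(2). Hence every $Df_j$ lies in $\hbar\cO^{sh}$. It follows that $\delta f_0$ and $\delta f$ are in the valuation ring and have the same residue, which lies in $E\subseteq k$.

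By Hensel's lemma, the algebraic closure of $K(\tilde h_1,\dots,\tilde h_m)$ is contained in $\cO^{sh}$ and maps isomorphically onto $k$. Let $\tilde h$ be the lift of $h$ to this field, and write $f_0=\tilde h+\hbar u$ with $u\in\cO^{sh}$. Let $\delta_0$ be the derivation of $k$ that extends $\delta|_K$ and kills the $h_i$. Taking residues in $\delta f_0=\delta\tilde h+Du$ and using the chain rule, we get
\[
\sum_i\frac{\partial h}{\partial h_i}\,g_i+\delta_0h+X\bar u\in k .
\]
By Lemma \ref{nosplitting} all the $\partial h/\partial h_i$ vanish. So $h\in K$, a contradiction.
\end{proof}

The claim and Lemma \ref{flows}(3) give (1), with $I$ nonempty. By Lemma \ref{flows}(2), $k$ and $k_0$ are the fields of constants of $X$ in $\ell$ and in $E$. Hence $E$ and $k$ are linearly disjoint over $k_0$, and (2) follows from (1) and \eqref{abhyankar}.

For (3), let $t$ be a transcendence basis of $E$ over $k_0$. The field $k_0(t,Xt)$ is $X$-stable. Let $Y$ be a smooth projective model of it over $k_0$, and fix $i\in I$. By (1), the generic point $x\in J_i(\ell)$ is algebraic over $k(Y)$, say of degree $\mu$. Each conjugate of $x$ over $k(Y)$ has logarithmic derivative $X_i$ with respect to $X$. Their sum $s\in J_i(k(Y))$ therefore has logarithmic derivative $\mu X_i\neq0$.

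So $s$ is a nonconstant rational map $Y_k\dashrightarrow J_i$. As $J_i$ is simple, $s$ induces a surjective homomorphism $\Alb(Y)_k\to J_i$. By Fact \ref{chow}, $J_i$ and this homomorphism are defined over $k_0$. Thus $s$ is the translate of a point $s_0\in J_i(k_0(Y))$ by a $k$-point. The logarithmic derivative of $s_0$ is again $\mu X_i$, so the coordinates of $X_i$ in a $k_0$-basis lie in $E\cap k=k_0$.
\end{proof}

\subsection{The criterion}

An abelian degeneration remains one when $K$ is replaced by a larger algebraically closed differential field.

\begin{Theorem}\label{criterion}
Suppose that $p$ has an abelian degeneration with $\dim J=\dim B=d\geq1$. Assume that, over $K$ and over all its algebraically closed differential extensions:
\begin{itemize}
\item[(a)] $J$ is simple and $X\neq0$;
\item[(b)] $(J,X)$ is not defined over an algebraically closed field $k_0$ with $K\subseteq k_0\subsetneq k$;
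\item[(c)] $J$ is not defined over $K$;
\item[(d)] the degeneration is nonsplit.
\end{itemize}
Then $p$ is minimal, orthogonal to the constants and geometrically trivial.
\end{Theorem}

\begin{proof}
The order of $p$ is $2d$. Proposition \ref{subfields} with $N=1$, together with (b), shows the following after any extension of $K$:
\begin{equation}\tag{$*$}
\text{every differential field $F$ with $K\subsetneq F\subseteq L^{\alg}$ has $\td F/K=2d$.}
\end{equation}
By Fact \ref{modeltheory}(i), after extending $K$, some tuple $x$ from $L^{\alg}$ realizes a minimal type. By $(*)$ we have $K\langle x\rangle^{\alg}=L^{\alg}$, so $p$ is minimal. A constant in $L^{\alg}\setminus K$ would generate a differential field of transcendence degree $1<2d$. So $p$ is orthogonal to the constants.

Suppose that $p$ is not geometrically trivial. By Fact \ref{modeltheory}(ii), after extending $K$, there is a generic element $x$ of a strongly minimal commutative $K$-definable group with coordinates in $L^{\alg}$. Its order is $2d$ by $(*)$. Put $L'=L(x)$ and $L'_2=\mathrm{Frac}(L'\otimes_KL')$. Let $x_1,x_2$ be the two copies of $x$, and let $\sigma$ be the involution exchanging the two factors. The element $x_1+x_2$ is again generic. So
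\[
F=K\langle x_1+x_2\rangle\subseteq L'_2
\]
has transcendence degree $2d$ over $K$, and it is fixed pointwise by $\sigma$.

The fibre product $\cM_2=\cM\times_{\A^1}\cM$ is an abelian degeneration of $p\otimes p$. Its base is $B\times B$ and its generic fibre is a product $J_1\times J_2$. It is nonsplit by \eqref{cocycle} and the K\"unneth formula. The varieties $J_1$ and $J_2$ are not isogenous. Otherwise, specializing the second point of $B$ to a general $K$-point would make $J$ isogenous to an abelian variety over $K$, against (c). So Proposition \ref{subfields} applies to $\cM_2$ and $F$.

We choose the valuation symmetrically. For a suitable $\tau=\hbar^{1/\nu}$, the restriction of $w$ to $L'(\tau)$ has uniformizer $\tau$. Let $\cO'$ be its valuation ring, which is essentially of finite type over $K$, and let $\ell'$ be its residue field. Since $K$ is algebraically closed, the Noetherian ring $\cO'\otimes_{K[\tau]}\cO'$ is a domain, and so is its quotient $\ell'\otimes_K\ell'$ by $\tau$. The localization at $(\tau)$ is thus a $\sigma$-invariant discrete valuation ring of $L'_2(\tau)$. It dominates the local ring of $\cM_2$ along $Z\times Z$. We use any extension of this valuation to the algebraic closure.

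Let $\ell,k,E,k_0,I$ now refer to $\cM_2$ and $F$. Extend the involution induced by $\sigma$ on the residue field to an automorphism of $\ell$. This automorphism preserves $k$ and exchanges $k(J_1)^{\alg}$ with $k(J_2)^{\alg}$. It also preserves $E$, which is the algebraic closure of the residue field of $F(\tau)$. As $I$ is nonempty, Proposition \ref{subfields}(1) forces $I=\{1,2\}$. Part (2) now reads $2d=2d+\td k_0/K$, so $k_0=K$. By part (3), $J_1$ is defined over $K$. By Fact \ref{chow} so is $J$, contradicting (c).
\end{proof}

\section{The generic Prym variety}

No derivation is involved in this section. Let $(C,p_1,\dots,p_n)$ be a smooth projective pointed curve over an algebraically closed field $K$. Put $S=\sum p_i$ and $\Omega=\omega_C(S)$. We assume that $\deg\Omega>0$, and we fix a nonzero class $\kappa\in H^1(C,\Omega^{-1})$; in particular $3g-3+n>0$. Let $r$ and $d\geq2$ be as in Theorem \ref{main}. Checking the cases $g=0$, $g=1$ and $g\geq2$ gives
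\begin{equation}\label{degree}
\deg\Omega^r(-S)=r(2g-2)+(r-1)n\geq\max(2g,1).
\end{equation}

\subsection{Spectral curves}

The Hitchin base is the vector space
\[
\fB=\bigoplus_{j=2}^rH^0(C,\Omega^j(-S)),
\]
on which $\G_m$ acts by $c\cdot(b_j)=(c^jb_j)$. It has dimension $d$ by Riemann--Roch. For $b\in\fB$, the spectral curve $\pi:\Sigma_b\to C$ is defined in the total space of $\Omega$ by
\[
Q(y)=y^r+b_2y^{r-2}+\dots+b_r=0 .
\]
Let $\lambda\in H^0(\Sigma_b,\pi^*\Omega)$ be the restriction of $y$. The powers of $\lambda$ give
\begin{equation}\label{push}
\pi_*\cO_{\Sigma_b}=\cO_C\oplus\Omega^{-1}\oplus\dots\oplus\Omega^{1-r}.
\end{equation}

Let $B\subseteq\fB$ be the open set where $\Sigma_b$ is smooth. It is nonempty. Indeed, $\Omega^r(-S)$ is base point free by \eqref{degree}. So a general $b_r$ has simple zeros as a section of $\Omega^r$, and then $y^r+b_r=0$ is smooth.

Let $b\in B$. Then $\pi^*p_i=rq_i$ for a point $q_i$, and we may view $\lambda$ as a rational $1$-form on $\Sigma_b$. By \eqref{push}, $\Sigma_b$ is connected and $\pi^*$ is injective on $\Pic^0(C)$. Hence the kernel $J_b$ of the norm map $\Pic^0(\Sigma_b)\to\Pic^0(C)$ is an abelian variety, the Prym variety. Its Lie algebra is $\bigoplus_{j=1}^{r-1}H^1(C,\Omega^{-j})$, which has dimension $d$ by Serre duality. We put
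\[
X_b=\lambda\cdot\pi^*\kappa\in\Lie J_b .
\]
This is $\kappa$ placed in the summand $j=1$, so $X_b\neq0$.

\begin{Lemma}\label{variation}
Let $b\in B$. The map sending $\dot b\in\fB$ to the variation of $\lambda$ over a fixed point of $C$,
\[
\dot\lambda=-\frac{\dot b_2\lambda^{r-2}+\dots+\dot b_r}{Q'(\lambda)},
\]
is an isomorphism from $\fB$ onto the space of regular $1$-forms on $\Sigma_b$ with trace zero.
\end{Lemma}

\begin{proof}
The zero divisor of $Q'(\lambda)$ is the ramification divisor of $\pi$. So division by $Q'(\lambda)$ identifies $\pi^*(\omega_C\otimes\Omega^{r-1})=\pi^*(\Omega^r(-S))$ with $\omega_{\Sigma_b}$. By \eqref{push}, the space of sections of this bundle is $\bigoplus_{j=1}^rH^0(\Omega^j(-S))\lambda^{r-j}$. By Euler's formula, the trace of $\lambda^{r-j}/Q'(\lambda)$ is $1$ for $j=1$ and $0$ for $2\leq j\leq r$.
\end{proof}

\subsection{Fields of definition and simplicity}

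Let $k=K(B)^{\alg}$ and let $b\in B(k)$ be the generic point. We drop the index $b$ from $\Sigma$, $J$ and $X$.

\begin{Proposition}\label{torelli}
Let $k_0$ be an algebraically closed field with $K\subseteq k_0\subseteq k$.
\begin{itemize}
\item[(1)] If $J$ is defined over $k_0$, then $\td k/k_0\leq1$. In particular $J$ is not defined over $K$.
\item[(2)] If $(J,X)$ is defined over $k_0$, then $k_0=k$.
\end{itemize}
\end{Proposition}

\begin{proof}
Suppose that $J$ is defined over $k_0$. The Jacobian of $\Sigma$ is isogenous to $J\times\Pic^0(C)_k$. By Fact \ref{chow} it is defined over $k_0$, together with its principal polarization. By Torelli's theorem, $\Sigma$ is defined over $k_0$.

Next consider the $k_0$-scheme of tuples $(\pi',q'_1,\dots,q'_n)$, where $\pi':\Sigma\to C$ has degree $r$ and $\pi'^*p_i=rq'_i$. In suitable local coordinates at $q_i$ and $p_i$, the map $\pi$ is $z^r$, and a first order deformation in this scheme has the form $(z-\epsilon a_i)^r(1+\epsilon u(z))$. So a tangent vector at $(\pi,q_1,\dots,q_n)$ is determined by a section of $\pi^*T_C$ vanishing to order at least $r-1$ at each $q_i$. The relevant line bundle has degree $r(2-2g)-(r-1)n$, which is negative by \eqref{degree}. The point is therefore isolated, and $\pi$ is defined over $k_0$.

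By \eqref{push}, $H^0(\Sigma,\pi^*\Omega)=H^0(C,\Omega)_k\oplus k\lambda$. The line $k\lambda$ is the kernel of the trace, so it is defined over $k_0$. Write $\lambda=c\lambda_0$ with $c\in k^*$ and $\lambda_0$ defined over $k_0$. Taking characteristic polynomials gives $b=c\cdot b_0$ with $b_0\in\fB(k_0)$. Hence $k=k_0(c)^{\alg}$. This proves (1), since $\td k/K=d\geq2$.

The inclusion $J\subseteq\Pic^0(\Sigma)$ is defined over $k_0$ by Fact \ref{chow}, and $X$ is $c$ times the nonzero $k_0$-rational vector $\lambda_0\cdot\pi^*\kappa$. So if $X$ is $k_0$-rational, then $c\in k_0$. This proves (2).
\end{proof}

The next proof uses the periods of $\lambda$ as local coordinates on $B$, as is usual for integrable systems (see \cite{DM}).

\begin{Proposition}\label{simple}
The abelian variety $J$ is simple.
\end{Proposition}

\begin{proof}
By Fact \ref{chow} and the Lefschetz principle we may take $K=\C$. Suppose that $J$ is isogenous to a product of two nonzero abelian varieties. Such a decomposition spreads out over an \'etale neighbourhood of the generic point of $B$. So there is a ball $U\subseteq B(\C)$ over which the constant local system
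\[
V=\ker\big(\pi_*:H^1(\Sigma_b,\C)\to H^1(C,\C)\big)\cong H^1(J_b,\C)
\]
splits as $V_1\oplus V_2$, compatibly with the Hodge subspaces: $H^{1,0}_b=W_{1,b}\oplus W_{2,b}$ with $0\neq W_{i,b}\subseteq V_i$.

The form $\lambda$ is its own variation in the direction of the $\G_m$-action. So it is regular with trace zero by Lemma \ref{variation}, and its class defines a holomorphic map $\Phi=(\Phi_1,\Phi_2):U\to V_1\oplus V_2$. Differentiate the periods of $\lambda$ over cycles avoiding the ramification points. This gives $d\Phi(\dot b)=[\dot\lambda]$, so $d\Phi$ is an isomorphism onto $H^{1,0}_b$.

Thus $\Phi_i$ has constant rank $\dim W_{i,b}$. After shrinking $U$, its image is a submanifold $\Lambda_i\subseteq V_i$ of positive dimension, $\Phi$ is an open embedding into $\Lambda_1\times\Lambda_2$, and
\[
H^{1,0}_b=T_{\Phi_1(b)}\Lambda_1\oplus T_{\Phi_2(b)}\Lambda_2 .
\]
We have $\Phi(c\cdot b)=c\,\Phi(b)$ for $c$ near $1$. So each $\Lambda_i$ is locally a cone, and its tangent space is constant along rays. Hence $H^{1,0}$ is locally constant on the sets $\{(c_1v_1,c_2v_2)\}$, which are surfaces when $v_1,v_2\neq0$. The period map of the polarized family $(J_b)$ therefore has rank at most $d-2$. So $J$ is defined over an algebraically closed field of transcendence degree at most $d-2$ over $\C$. This contradicts Proposition \ref{torelli}(1).
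\end{proof}

\section{Isomonodromy equations}

\subsection{The degeneration}

Let $(K,\delta)$, $C$, $S$ and $r$ be as in Theorem \ref{main}. Cover $C$ by affine open sets $C_\alpha$, and lift $\delta$ to derivations $\delta_\alpha$ of $\cO(C_\alpha)$ that preserve the ideal of $S$. The differences $\xi_{\alpha\beta}=\delta_\alpha-\delta_\beta$ are sections of $T_C(-S)=\Omega^{-1}$. Their class $\kappa\in H^1(C,\Omega^{-1})$ is the \emph{Kodaira--Spencer class}, and we are assuming that $\kappa\neq0$. The \emph{exponents} are constants $\theta_{i,j}\in K$, for $1\leq i\leq n$ and $1\leq j\leq r$, with $\sum_j\theta_{i,j}=0$ for each $i$.

A logarithmic \emph{$\hbar$-connection} on a bundle $\cE$ of rank $r$ is a map $\nabla:\cE\to\cE\otimes\Omega$, linear over the base, with $\nabla(fs)=f\nabla s+\hbar\,s\otimes df$. For $\hbar=1$ it is a connection, and for $\hbar=0$ it is a Higgs field.

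\begin{Fact}[{\cite[Section 2 and Theorem 4.7]{Si1}}]\label{simpson}
Stable logarithmic $\hbar$-connections of rank $r$ and degree $0$ have a quasi-projective moduli space over $\A^1$. It carries a universal family \'etale locally.
\end{Fact}

Let $\cM'$ be the locally closed subscheme defined by the following conditions:
\begin{itemize}
\item $\det(\cE,\nabla)\cong(\cO_C,\hbar d)$;
\item the residue at $p_i$ has characteristic polynomial $\prod_j(y-\hbar\theta_{i,j})$ and is a regular matrix, that is, it has a cyclic vector.
\end{itemize}
The regular matrices form the dense conjugacy class among the matrices with a given characteristic polynomial.

We now define the isomonodromy derivation. Let $\epsilon^2=0$. The base change of $(C,S)$ along $a\mapsto a+\epsilon\hbar\,\delta a$ is obtained by gluing the $C_\alpha[\epsilon]$ through $1+\epsilon\hbar\,\xi_{\alpha\beta}$. Given a family $(\cE,\nabla)$ in $\cM'$, glue the $\cE|_{C_\alpha}[\epsilon]$ through
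\begin{equation}\label{glue}
1+\epsilon\nabla_{\xi_{\alpha\beta}} .
\end{equation}
These maps respect $\nabla$, because $[\nabla_\xi,\nabla_\eta]=\hbar\nabla_{[\xi,\eta]}$ on a curve. The condition on the determinant is preserved, and so are the conditions on the residues, since the exponents are constants. The construction is functorial. So it defines a derivation $D$ of $\cO_{\cM'}$ with $D|_K=\hbar\delta$ and $D\hbar=0$.

The restriction of $D$ to $\hbar=1$ extends $\delta$, and we again denote it by $\delta$. This is the \emph{isomonodromy equation}. Rescaling $\nabla$ identifies $\cM'|_{\hbar\neq0}$ with $\cM'|_{\hbar=1}\times\G_m$, and there $D=\hbar\delta$ by \eqref{glue}.

On $\hbar=0$ the residues are nilpotent, so the characteristic polynomial of the Higgs field $\varphi$ gives a morphism $\chi$ to $\fB$. Put $Z=\chi^{-1}(B)$. We use the spectral correspondence, which is compatible with families.

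\begin{Fact}[{\cite[Proposition 3.6]{BNR}}]\label{bnr}
If $\Sigma_b$ is smooth, then $\cL\mapsto(\pi_*\cL,\pi_*\lambda)$ identifies line bundles on $\Sigma_b$ with $\Omega$-valued Higgs bundles of characteristic polynomial $Q$.
\end{Fact}

These Higgs bundles are stable, since they have no proper nonzero invariant subbundle. Their residues are regular, since the fibre of $\pi_*\cL$ at $p_i$ is free of rank one over $K[y]/(y^r)$. The condition $\det\pi_*\cL\cong\cO_C$ fixes the norm of $\cL$. Hence $Z\to B$ is smooth and proper, and its fibres are torsors under the $J_b$.

\begin{Lemma}\label{smooth}
The morphism $\hbar:\cM'\to\A^1$ is smooth along $Z$. The vector field induced by $D$ on $Z$ is tangent to the fibres of $\chi$, and it equals $X_b$, up to sign, on the fibre over $b$.
\end{Lemma}

\begin{proof}
The characteristic polynomial map is smooth on regular matrices, so deformations lift locally on $C$. The obstruction to a global lift at $(\cE,\varphi)\in Z$ lies in $\mathbb H^2$ of the complex $\operatorname{ad}\varphi:\mathfrak{sl}(\cE)\to\mathcal N$. Here $\mathcal N\subseteq\mathfrak{sl}(\cE)\otimes\Omega$ consists of the sections whose residue at each $p_i$ lies in the image of $\operatorname{ad}(\operatorname{Res}_{p_i}\varphi)$. By Serre duality, this $\mathbb H^2$ is dual to the space of traceless endomorphisms of $\cE$ commuting with $\varphi$. That space is zero by stability.

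For $\hbar=0$ the gluing \eqref{glue} becomes $1+\epsilon\varphi(\xi_{\alpha\beta})$. Under Fact \ref{bnr} this leaves $\Sigma_b$ unchanged and multiplies the transition functions of $\cL$ by $1+\epsilon\lambda(\xi_{\alpha\beta})$.
\end{proof}

\begin{Definition}
Remove from $\cM'$ the points with $\hbar=0$ outside $Z$, and the points where $\hbar$ is not smooth. Let $\cM$ be the connected component of the result that contains $Z$. The \emph{principal component} is $M=\cM|_{\hbar=1}$.
\end{Definition}

The variety $\cM$ is stable under rescaling, so $\cM\setminus Z\cong M\times\G_m$. Thus $M$ is an irreducible open subset of the moduli space of connections, of dimension $\dim Z=2d$. Let $p$ be the generic type of $(M,\delta)$. By Lemma \ref{smooth}, $\cM$ is an abelian degeneration of $p$, and its generic fibre is the pair $(J,X)$ of Section 4.

\subsection{The linearization}

Let $\Pic^\natural(\Sigma)$ be the moduli space of line bundles on $\Sigma$ with a regular connection. It is a torsor over $\Pic^0(\Sigma)$ under $H^0(\Sigma,\omega_\Sigma)$.

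\begin{Fact}[{\cite[Chapter I]{MM}}]\label{universal}
$\Pic^\natural(\Sigma)$ is the universal vector extension of $\Pic^0(\Sigma)$. In particular its class $H^0(\Sigma,\omega_\Sigma)^*\to H^1(\Pic^0(\Sigma),\cO)$ is an isomorphism.
\end{Fact}

\begin{Proposition}\label{nonsplit}
The degeneration $\cM$ is nonsplit.
\end{Proposition}

\begin{proof}
We work over $k$, and we will map the affine bundle $P\to J$ to $\Pic^\natural(\Sigma)$. Let $\cL$ be a Poincar\'e bundle on $J\times\Sigma$, so that $z\in J$ is the Higgs bundle $\pi_*\cL_z$. Let $\Sigma^\circ\subseteq\Sigma$ be the preimage of the complement of the branch locus of $\pi$. Note that the branch locus contains $S$. On $J\times\Sigma^\circ$, the form $\lambda$ is a simple eigenvalue of $\pi^*\varphi$. Let $\Pi$ be the corresponding spectral projector. Its image is identified with $\cL$ by the map $\pi^*\pi_*\cL\to\cL$.

Let $T\to J$ be \'etale, and let $v$ be a field of tangent vectors to $\cM_k$ along $T$ with $d\hbar(v)=1$. Such fields exist locally. After refining $T$, Fact \ref{simpson} represents $v$ by a family of $\hbar$-connections over $T[\hbar]/(\hbar^2)$ that deforms $\pi_*\cL$. In a local frame it reads
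\[
\nabla=\varphi+\hbar(d+\psi).
\]
Put $\nabla^v=\Pi\circ(d+\psi)$ on the image of $\Pi$. Under a change of frame independent of $\hbar$, the operator $d+\psi$ transforms as a connection. A change of frame $1+\hbar\gamma$ adds $[\varphi,\gamma]$ to $\psi$, and $\Pi[\varphi,\gamma]\Pi=0$. So $\nabla^v$ is a well defined connection on $\cL$ over $T\times\Sigma^\circ$, relative to $T$.

Now add to $v$ a vector field $v'$ tangent to $Z$. This adds to $\psi$ the variation $\dot\varphi$ of the Higgs field along $v'$. The first order perturbation formula for a simple eigenvalue gives $\Pi\dot\varphi\Pi=\dot\lambda\,\Pi$. Hence
\begin{equation}\label{affine}
\nabla^{v+v'}=\nabla^v+\dot\lambda ,
\end{equation}
where $\dot\lambda$ is the form attached to $d\chi(v')\in\fB_k$ in Lemma \ref{variation}.

In particular $\nabla^v$ depends only on the image of $v$ in $P$. Moreover $\dot\lambda$ is regular on all of $\Sigma$. So the polar parts of $\nabla^v$ at the points of $\Sigma\setminus\Sigma^\circ$ do not depend on $v$. Nor do they depend on the choice of a local frame of $\cL$. Their coefficients therefore descend to regular functions on the complete variety $J$, and so they are constant.

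Fix a point $v_0$ of $P$, lying over $z_0\in J$. For $v\in P_z$, the connection induced by $\nabla^v$ and $\nabla^{v_0}$ on $\cL_z\otimes\cL_{z_0}^{-1}$ then has no poles. We obtain a morphism $P\to\Pic^\natural(\Sigma)$ over the embedding $J\to\Pic^0(\Sigma)$, $z\mapsto\cL_z\otimes\cL_{z_0}^{-1}$. By \eqref{affine} it is equivariant for the inclusion $T_bB=\fB_k\to H^0(\Sigma,\omega_\Sigma)$. It follows that the composite
\[
H^0(\Sigma,\omega_\Sigma)^*\longrightarrow H^1(\Pic^0(\Sigma),\cO)\longrightarrow H^1(J,\cO_J)
\]
factors through $e:T_b^*B\to H^1(J,\cO_J)$. The first arrow is an isomorphism by Fact \ref{universal}. The second is surjective by Poincar\'e's reducibility theorem. So $e$ is a surjection between spaces of dimension $d$, and is therefore injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Theorem \ref{criterion} to $\cM$. We have $X\neq0$, so (a) is Proposition \ref{simple}. Conditions (b) and (c) are Proposition \ref{torelli}, and (d) is Proposition \ref{nonsplit}. The construction of $\cM$ commutes with extension of $K$, and $\kappa$ remains nonzero. So the four conditions hold over every extension as well.
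\end{proof}

\subsection{Applications}

\begin{Corollary}\label{irreducible}
In the setting of Theorem \ref{main}, let $K=K_0\subseteq\dots\subseteq K_s$ be a tower of differential fields. Suppose that each $K_{i+1}/K_i$ either has transcendence degree less than $2d$, or is generated by a tuple whose strong type over $K_i$ is internal to the constants. Then every generic solution $a$ satisfies $\td K_s(a)/K_s=2d$.
\end{Corollary}

The second kind of step includes Picard--Vessiot extensions of any order and all other strongly normal extensions, in particular those given by abelian functions. Umemura's classical functions lie in such towers. So no element of $K(a)\setminus K$ is classical.

\begin{proof}
Otherwise, take $i$ such that $a$ is generic over $K_i$ but not over $K_{i+1}$. By minimality $a$ is algebraic over $K_{i+1}$, so $\td K_{i+1}/K_i\geq2d$. The step is then of the second kind, which contradicts orthogonality to the constants.
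\end{proof}

\begin{Corollary}\label{schles}
Let $r\geq2$ and $n\geq4$, with $(n,r)\neq(4,2)$, and fix arbitrary characteristic polynomials over $\C$ for $A_1,\dots,A_n$. View the Schlesinger system \eqref{schlesinger}, modulo conjugation, as an equation over $K=\C(t_1,\dots,t_n)^{\alg}$ for any one of the derivations $\partial/\partial t_i$. Its generic type is minimal, orthogonal to the constants and geometrically trivial, and Corollary \ref{irreducible} applies to it. In particular this holds for the Garnier systems in two or more variables.
\end{Corollary}

\begin{proof}
Subtracting scalar matrices, we may assume that the $A_j$ have trace zero. We have $\kappa\neq0$, because some cross-ratio of the poles depends on $t_i$. The system \eqref{schlesinger} expresses the flatness of $d-\sum A_j\,d\log(x-t_j)$, so it is the isomonodromy equation for connections on the trivial bundle over $\mathbb P^1$. It remains to see that its phase space is birational to $M$.

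For $g=0$, the bundles $\cL_z\otimes\pi^*\cO(-1)$ run through all line bundles of Euler characteristic zero on $\Sigma$. A general one has no sections, and then $\pi_*\cL_z$ is trivial. Triviality is an open condition on bundles over $\mathbb P^1$. So $M$ is birational to a component of the phase space.

That space is irreducible. Indeed, the variety of tuples $(A_j)$ is the image of a fibre of the moment map for the star-shaped quiver with $n$ legs, with dimension $r$ at the centre and $r-1,\dots,1$ along each leg. For $n\geq4$ this dimension vector lies in the fundamental region and is not among the exceptions of \cite[Theorem 8.1]{CB}. The fibre is then irreducible by \cite[Theorem 1.2]{CB}.
\end{proof}

\begin{Remark}
For $n=0$, $M$ is dense in the moduli space of irreducible $SL_r$-connections. The space of $GL_r$-connections is irreducible \cite[Theorem 11.1]{Si2}. So tensoring with $r$-torsion line bundles permutes the components of the $SL_r$ space transitively. This action preserves $Z$, and hence $M$.
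\end{Remark}

\begin{Corollary}\label{dense}
Consider any non-isotrivial family of smooth pointed curves over a smooth complex curve $T$, with $g,n,r$ as in Theorem \ref{main}, and any exponents. Then the isomonodromy foliation of the relative space $M$ has no nonconstant rational first integral, and the leaf through a very general point is Zariski dense. The same holds on all fibre powers of $M$ over $T$.
\end{Corollary}

\begin{proof}
The data are defined over a countable algebraically closed field $k_0\subseteq\C$. Take $K=k_0(T)^{\alg}$, with a nonzero $k_0$-linear derivation. Non-isotriviality gives $\kappa\neq0$. Consider a point of the $s$-th fibre power that is generic over $k_0$. The germ of leaf through this point realizes $p^{\otimes s}$ in a field of germs of meromorphic functions on $T$. As $p$ is orthogonal to the constants, so is $p^{\otimes s}$. This realization is therefore independent from $\C$ over $K$, which means that the leaf is Zariski dense over $\C$. A rational first integral is constant on such a leaf, and hence constant.
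\end{proof}

\end{document}
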